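# Exact Operator Spaces Need Not Be Locally Reflexive

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $\lambda>1$ we construct a separable operator space with exactness constant at most $\lambda$ which is not locally reflexive. This answers negatively the question whether exactness implies local reflexivity for operator spaces. It also shows that the theorem of Effros, Ozawa and Ruan, which gives a positive answer for $\lambda=1$, is best possible. Our space contains the compact operators, and there is no completely bounded projection onto them. The proof combines a weighted pairing, resembling that of Pisier and Shlyakhtenko, with an elementary tower of finite coverings.

## Introduction

Exactness and local reflexivity are two of the basic local properties of $C^*$-algebras (see [AB, EH]). Both make sense for an operator space $X$. The *exactness constant* $ex(X)$, introduced in [P1], is the infimum of the numbers $\lambda$ such that every finite dimensional subspace of $X$ is $\lambda$-completely isomorphic to a subspace of a matrix algebra. The space is *exact* if $ex(X)<\infty$. It is *$C$-locally reflexive* if every complete contraction from a finite dimensional operator space $E$ to $X^{**}$ is a point weak-$*$ limit of maps $v\colon E\to X$ with $\|v\|_{cb}\le C$. It is *locally reflexive* if this holds for some $C$.

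Kirchberg [Ki] proved that exact $C^*$-algebras are locally reflexive. Effros, Ozawa and Ruan [EOR] extended this by showing that $X$ is $1$-locally reflexive whenever $ex(X)=1$. (In [EOR] the word "exact" refers to this case.) The exactness constant of a $C^*$-algebra is $1$ or $\infty$, but that of an operator space can take other values. This leaves the following problem, for which we refer to [P2, Chapter 18].

**Problem 0.1.** *Is every exact operator space locally reflexive?*

To our knowledge, the answer was not known under the hypothesis $ex(X)\le\lambda$ for any $\lambda>1$. The recent preprint [ZD] concerns the converse implication, for $C^*$-algebras. We show that the answer is negative for every $\lambda>1$.

**Theorem 0.2.** *For every $\lambda>1$ there is a separable operator space $X$, with $K(\ell_2)\subset X\subset B(\ell_2)$, such that $ex(X)\le\lambda$ and $X$ is not locally reflexive.*

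This follows from a statement about operator space structures on one finite dimensional space. If $H$ is a linear map on $F$ and $a\in M_m\otimes F$, we write $H(a)$ for $(id\otimes H)(a)$.

**Theorem 0.3.** *Let $1<\lambda\le2$ and let $D\ge2$ be an integer. There are a finite dimensional vector space $F$, linear maps $H_k\colon F\to M_{N_k}$ $(k\ge1)$ and matrices $a_l$ over $F$ $(l\ge1)$ with the following properties. For $f\ne0$ the sequence $\|H_k(f)\|$ is bounded and bounded away from $0$. For every matrix $a$ over $F$,*
$$\|H_l(a)\|\le\lambda\|H_k(a)\|\qquad(k<l).\tag{0.1}$$
*For every $l$,*
$$\|H_l(a_l)\|\ge1/2\qquad\text{and}\qquad\limsup_{k\to\infty}\|H_k(a_l)\|\le\lambda^{-D}.\tag{0.2}$$

The idea of unequal row and column weights comes from the proof of the operator space Grothendieck theorem of Pisier and Shlyakhtenko [PS, Lemma 2.4]. They pair a free family with its mirror image at a vacuum vector. The family depends on weights. Its norm is bounded by a row term and a column term which vary with the weights, while *the pairing equals $1$ for all weights*.

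We use finite matrices with two similar features. The weight is the index of a subgroup of a finite vector space, the pairing is (1.4), and the two-term bound is (2.2). Raising the weight costs nothing in the pairing, and it allows a family of fixed size to dominate all later families. This can be done $D-1$ times in succession, for a prescribed $D$. We then tensor $D$ families with different weights and rotate their positions. Only one factor is reset at each passage from $k$ to $l$. The loss is therefore $\lambda$, while the gain is of order $\lambda^D$.

Several other ideas are borrowed. Testing a family against its conjugate is familiar from [JP], and the splitting used for (2.2) is a version of one in [HP]. The non-exact groups of Gromov [Gr] and Osajda [Os], and Willett's result on large girth [W], suggested placing finite graphs of large girth at all scales. Our coverings were suggested by the homology covers and walls of [AGS] and by special cube complexes [HW]. The contrast between $\lambda=1$ and $\lambda>1$ has a Banach space precedent in [BD]. No theorem from these papers is needed below.

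## §1. Background

**1.1.** We refer to [ER, P2] for operator spaces, and use the following standard facts.

- Completely bounded maps can be tensored for the minimal norm, and the c.b. norms multiply.
- $M_m(X^{**})=M_m(X)^{**}$ isometrically.
- For maps defined on a fixed finite dimensional space, pointwise convergence to $0$ implies convergence to $0$ in c.b. norm.
- If $X_1\subset X_2\subset\cdots$ have dense union in $X$, then $ex(X)\le\sup_k ex(X_k)$. This follows from the usual perturbation lemma.

**1.2.** We write $\mathrm{Tr}$ for the usual trace and $\mathrm{tr}$ for the normalized trace. If $Z\in M_k\otimes M_N$ is positive and $e$ is a projection in this algebra, then
$$Z\le2eZe+2(1-e)Z(1-e)\qquad\text{and}\qquad Z\le k\,\big(1\otimes(\mathrm{Tr}\otimes id)(Z)\big).\tag{1.1}$$
The first inequality expresses the positivity of $(2e-1)Z(2e-1)$. For the second, average the conjugates of $Z$ by the $k^2$ Weyl unitaries of $M_k$, one of which is $1$. In inequalities we often write $B$ for $1\otimes B$.

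**1.3.** Until the proof of Theorem 0.2 we fix $D\ge2$ and put
$$n=r=97,\qquad G=\mathbb F_r^{\,3D+4},\qquad\delta=\frac1{16D},\qquad\eta=(n^{-1/2}+r^{-1/2})^2=\frac4{97}.$$

A *system* is a non-empty finite set $Y$ with $n$ free actions of $G$, written $y\mapsto y+_sg$ $(1\le s\le n)$, together with a finite set $W$ of *colours* and a map
$$c\colon Y\times\{1,\dots,n\}\to W\qquad\text{such that}\qquad c(y+_sg,s)=c(y,s).$$
The actions need not commute.

A *step* is a triple $(y,s,g)$ with $g\ne0$. It leads from $y$ to $y+_sg$, and has colour $c(y,s)$ and *increment* $g$. A *walk* is a finite sequence of consecutive steps. A *path* is a non-empty walk in which successive steps use different indices $s$.

A *field* on $Y$ is a map $K$ from $W$ to the set of subspaces of $G$. Inclusions and intersections of fields are taken colour by colour, and $\operatorname{codim}K=\max_w\operatorname{codim}K(w)$. The constant field with value $G$ is denoted by $G$.

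A *$K$-step* is a step with $g\in K(c(y,s))$. A $K$-walk or $K$-path is one made of $K$-steps. The reverse of a $K$-step is a $K$-step, so $Y$ is partitioned into classes connected by $K$-walks. We call them *$K$-tiles*. The *colours of a tile* $T$ are the $c(y,s)$ with $y\in T$ and $1\le s\le n$. We say that $K$ is *flat* on $Y$ if, along every closed $K$-walk and for every colour $w$, the increments of the steps of colour $w$ add up to $0$.

A *covering* $Y'\to Y$ consists of maps $\pi\colon Y'\to Y$ and $\pi\colon W'\to W$ such that
$$\pi(y+_sg)=\pi(y)+_sg,\qquad\pi(c'(y,s))=c(\pi(y),s).$$
A field $K$ on $Y$ is then also regarded as a field on $Y'$, by composition. A step of $Y'$ is a $K$-step iff its image is one. Each $K$-tile $T'$ of $Y'$ maps onto a $K$-tile $T$ of $Y$, and the colours of $T'$ map onto those of $T$. If both maps are injective for every $T'$, we call the covering *$K$-faithful*. Such coverings are stable under composition, and they preserve the flatness of $K$.

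**1.4.** Let $I=\{1,\dots,n\}\times\widehat G$. For a field $K$ on $Y$ and $\alpha=(s,\chi)\in I$, define $P^K_\alpha$ on $\ell_2(Y)$ by
$$(P^K_{s,\chi}\xi)(y)=\frac1{|K(w)|}\sum_{g\in K(w)}\overline{\chi(g)}\,\xi(y+_sg),\qquad w=c(y,s).$$
This is the orthogonal projection onto the functions satisfying $\xi(y+_sg)=\chi(g)\xi(y)$ for all $y$ and all $g\in K(c(y,s))$. For a family $A=(A_\alpha)_{\alpha\in I}$ of positive $m\times m$ matrices, put
$$Q_K(A)=\sum_\alpha A_\alpha\otimes P^K_\alpha .$$
Smaller fields give larger projections, so
$$K'\subset K\quad\Longrightarrow\quad0\le Q_K(A)\le Q_{K'}(A)\le\sum_\alpha A_\alpha\otimes1.\tag{1.2}$$
We call $A$ *balanced* if
$$\sum_\chi A_{s,\chi}\le1/n\qquad(1\le s\le n).\tag{1.3}$$

The operator $\sum_\chi P^K_{s,\chi}$ is multiplication by the index $[G:K(c(y,s))]$. This index is our weight. In particular $\sum_\chi P^G_{s,\chi}=1$, so the *mirror family* $A^Y_\alpha=n^{-1}\overline{P^G_\alpha}$ is balanced. Let $\Omega=|Y|^{-1/2}\sum_ye_y\otimes e_y$. Since $P^G_\alpha\le P^K_\alpha$, we have for every field $K$
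$$\langle Q_K(A^Y)\Omega,\Omega\rangle=\frac1n\sum_\alpha\mathrm{tr}(P^G_\alpha P^K_\alpha)=1.\tag{1.4}$$

## §2. Proofs

We begin with two coverings of a system $Y$. Both are defined on $Y\times G^W$, with the actions
$$(y,h)+_sg=(y+_sg,\ h+g\,e_{c(y,s)}),$$
where $g\,e_w$ has value $g$ at $w$ and $0$ elsewhere.

The first covering, denoted by $Y^+$, keeps the old colours. The second, denoted by $Y^{\mathcal K}$, depends on a family $\mathcal K$ of fields on $Y$. Call two colours *linked* (for $\mathcal K$) if they are equal, or are colours of one $K$-tile for some $K\in\mathcal K$. Let $N(w)$ be the set of colours linked to $w$. The colouring of $Y^{\mathcal K}$ is
$$c'((y,h),s)=\big(w,\ h|_{W\setminus N(w)}\big),\qquad w=c(y,s).$$
It is constant on the orbits of the $s$-th action because $w\in N(w)$.

**Lemma 2.1.** *Every field on $Y$ is flat on $Y^+$. If $K\in\mathcal K$ is flat on $Y$, then both $Y^+\to Y$ and $Y^{\mathcal K}\to Y$ are $K$-faithful.*

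**Proof.** Along a walk, $h(w)$ changes by the sum of the increments of the steps whose colour in $Y$ is $w$. This gives the first assertion.

Let $T'$ be a $K$-tile in $Y\times G^W$, with image $T$. Two points of $T'$ with the same image are joined by a $K$-walk whose image is closed. By flatness they coincide. Moreover, $h$ varies on $T'$ only at the colours of $T$. If $w$ is one of these colours, all of them belong to $N(w)$. Thus on $T'$ the colour in $Y^{\mathcal K}$ is determined by the colour in $Y$. ∎

Consider a path whose steps have colours $c_1,c_2,\dots$. We say that it has *window $(L,R)$* for $\mathcal K$ if

- $c_t\ne c_u$ whenever $0<|t-u|\le R$, and
- $c_t$ and $c_u$ are not linked whenever $L\le|t-u|\le R$.

Coverings map linked colours to linked colours. Hence a window passes from a path to its lifts.

**Lemma 2.2.** *Let $\gamma$ be a path in $Y^{\mathcal K}$, with colours $c'_t$, whose image in $Y$ has window $(L,R)$ for $\mathcal K$, where $L\ge1$.*

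*(i) If $R\ge2L$, then $\gamma$ has window $(L,2R)$ for $\mathcal K$.*

*(ii) Let $\kappa$ be any field on $Y$. Suppose that $0<u-t\le R$ and that $c'_t,c'_u$ are colours of one $\kappa$-tile of $Y^{\mathcal K}$. Then the $v$-th step of $\gamma$ is a $\kappa$-step for $t+L\le v\le u-L$.*

**Proof.** Let the $t$-th step have increment $g_t$, endpoint $(y_t,h_t)$, and colour $c_t$ in $Y$. Take $t<v<u$ with both $v-t$ and $u-v$ in $[L,R]$, and put $w=c_v$. The colour $w$ occurs only once among $c_t,\dots,c_u$, so
$$h_u(w)-h_t(w)=g_v\ne0.\tag{2.1}$$
Also $w\notin N(c_t)\cup N(c_u)$. Therefore $c'_t$ records the value $h_t(w)$ and $c'_u$ records $h_u(w)$. In particular $c'_t\ne c'_u$.

Suppose that $c'_t$ and $c'_u$ are colours of one $\kappa$-tile $T'$. By (2.1), $T'$ contains two points whose $w$-coordinates differ by $g_v$. Along a $\kappa$-walk this coordinate changes only at steps whose colour in $Y$ is $w$, and only by elements of $\kappa(w)$. Hence $g_v\in\kappa(w)$, and $w$ is a colour of the image of $T'$. The first conclusion proves (ii).

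For (i) it remains to consider $R<u-t\le2R$. We may take $v=\lfloor(t+u)/2\rfloor$. If $c'_t$ and $c'_u$ were linked, the second conclusion would show that $w$ is linked to $c_t$, which it is not. ∎

We next build a tower of coverings $Y_0\leftarrow Y_1\leftarrow\cdots$, with colour sets $W_k$, together with integers $\ell_k\ge1$ $(k\ge1)$. Let $\mathcal D_k$ denote the finite set of all fields on $Y_{k-1}$ whose values have codimension exactly $3$.

A path in $Y_{k-1}$, or in a system covering it, is *$k$-admissible* if there are no $j\le k$ and $\kappa\in\mathcal D_j$ for which it contains $\ell_j$ consecutive $\kappa$-steps. Every path is $0$-admissible.

**Proposition 2.3.** *Given integers $R_k\ge1$, the tower can be chosen so that the following hold.*

*(i) If $\kappa\in\mathcal D_j$ and $j\le k\le l$, then $Y_l\to Y_k$ is $\kappa$-faithful.*

*(ii) A $(k-1)$-admissible path in $Y_k$ of length at most $\max\{\ell_k,R_k\}$ has pairwise distinct colours and is not closed.*

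*(iii) $|\mathcal D_k|\,r^{-\ell_k}\le\delta2^{-k}$.*

**Proof.** Put $\mathcal K_k=\mathcal D_1\cup\dots\cup\mathcal D_k$. We also arrange that the fields in $\mathcal K_k$ are flat on $Y_k$, and that for some $L_k$ all $k$-admissible paths in $Y_k$ have window $(L_k,2L_k)$ for $\mathcal K_k$.

Take $Y_0=G^n$, where the $s$-th action translates the $s$-th coordinate, and let $c(y,s)=(s,(y_j)_{j\ne s})$. Here $\mathcal K_0$ is empty. Successive steps of a path have different indices. If steps $t$ and $t+2$ have the same index $s$, the step between them changes a coordinate other than $s$. So every path has window $(1,2)$, and we take $L_0=1$.

Suppose that $Y_{k-1}$ has been constructed, and write $L=L_{k-1}$. Choose $\ell_k$ satisfying (iii), and put $L_k=2L+\ell_k$. Apply the operation $Y\mapsto Y^{\mathcal K_{k-1}}$ repeatedly. By Lemma 2.2(i) we reach a system in which all $(k-1)$-admissible paths have window $(L,R)$ for $\mathcal K_{k-1}$, with $R\ge\max\{2L_k,R_k\}$. Apply the operation once more and call the result $Z$.

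Consider steps $t,u$ of a $k$-admissible path in $Z$, with $L_k\le u-t\le R$. If their colours were colours of one $\kappa$-tile with $\kappa\in\mathcal D_k$, Lemma 2.2(ii) would give more than $\ell_k$ consecutive $\kappa$-steps. Thus the path has window $(L_k,R)$ for $\mathcal K_k$.

Set $Y_k=Z^+$. The windows persist, and every field is flat on $Y_k$. By Lemma 2.1, each covering used between $Y_{k-1}$ and $Y_k$ is faithful for the fields in $\mathcal K_{k-1}$. This gives (i). A path as in (ii) has distinct colours, since its length is at most $R$. It is not closed, since the field $G$ is flat on $Y_k$. ∎

A *line field* is a field whose values have dimension one. The next lemma is our counterpart of [PS, Lemma 2.4(i)]. For $S\subset Y$ we denote by $1_S$ the corresponding projection.

**Lemma 2.4.** *Let $\Lambda$ be a line field on a system $Y$, let $S\subset Y$, and let $p\ge1$ be an integer. Suppose that no closed $\Lambda$-path of length at most $2p+1$ has all its points in $S$. Then for every balanced $A$,*
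$$\mathrm{tr}\big[(1_SQ_\Lambda(A)1_S)^p\big]\le\eta^p.$$

**Proof.** Call *block* a pair $b=(s,O)$, where $O=y+_s\Lambda(c(y,s))$ for some $y$. For fixed $s$ these sets partition $Y$ into sets of size $r$. We have
$$Q_\Lambda(A)=\sum_bQ_b,\qquad Q_{(s,O)}=\sum_\chi A_{s,\chi}\otimes1_OP^\Lambda_{s,\chi}1_O.$$
By (1.3), $0\le Q_b\le1/n$, and the diagonal entry of $Q_b$ at each point of $O$ is at most $1/(nr)$.

Form the bipartite incidence graph of the points of $S$ and the blocks. A cycle of length $2d$ in it gives a closed $\Lambda$-path of length $d$ in $S$. So its girth is at least $4p+4$, and the ball of radius $2p+1$ about a point $y\in S$ is a tree. Root this tree at $y$, and let $S_0$ be the set of points of $S$ in it.

Let $\xi$ be a vector supported in $S_0$. Split its restriction to each block $b$ of the tree as $\xi'_b+\xi''_b$, where $\xi'_b$ is supported on the children of $b$ and $\xi''_b$ on its parent. A point is a child of at most one block, and the parent of at most $n$ blocks. Hence
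$$\langle Q_\Lambda(A)\xi,\xi\rangle^{1/2}\le\Big(\sum_b\|Q_b^{1/2}\xi'_b\|^2\Big)^{1/2}+\Big(\sum_b\|Q_b^{1/2}\xi''_b\|^2\Big)^{1/2}\le(n^{-1/2}+r^{-1/2})\|\xi\|.\tag{2.2}$$
Thus $\|1_{S_0}Q_\Lambda(A)1_{S_0}\|\le\eta$. The diagonal entry at $y$ of $(1_SQ_\Lambda(A)1_S)^p$ does not change when $S$ is replaced by $S_0$, so its norm is at most $\eta^p$. The diagonal entries outside $S$ vanish. ∎

Lemma 2.4 controls moments, whereas we need norms. We will correct for the exceptional points and eigenvalues by a change of density. The correction must be compatible with averaging over $\mathcal D_k$.

For each $k\ge1$ choose a finite set $\mathcal A_k$ of balanced families of size $k$ which is $\eta$-dense among all such families, for the distance $\sum_\alpha\|A_\alpha-A'_\alpha\|$. Choose $p_k$ with
$$k^2|\mathcal A_k|\,2^{-p_k}\le\delta2^{-k},$$
and fix a tower as in Proposition 2.3 with $R_k=2p_k+1$.

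Let $1\le j\le l$. A path in $Y_l$ is *bad of order $j$* if it has length $\ell_j$, is $(j-1)$-admissible, and is a $\kappa$-path for some $\kappa\in\mathcal D_j$. By Proposition 2.3(ii), the colours of such a path have distinct images in $W_j$.

Let $\Lambda$ be a line field on $Y_l$. Denote by $\nu_j(\Lambda)$ the diagonal operator whose entry at $y$ is the number of bad $\Lambda$-paths of order $j$ starting at $y$. For $k\le l$, let $S=S_k(\Lambda)$ be the set of points where $\nu_j(\Lambda)$ vanishes for all $j<k$. Define a positive operator on $\ell_2(Y_l)$ by
$$\Theta_k(\Lambda)=k(2\eta)^{1-p_k}\sum_{A\in\mathcal A_k}(\mathrm{Tr}\otimes id)\big[(1_SQ_\Lambda(A)1_S)^{p_k}\big].$$

If $K$ is a field on $Y_l$ with non-zero values, let $\mathbb E_{\Lambda\subset K}$ be the average over all line fields on $Y_l$ contained in $K$. Thus the lines $\Lambda(w)\subset K(w)$, $w\in W_l$, are independent and uniform. Put
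$$\beta_j(K)=\mathbb E_{\Lambda\subset K}\,\nu_j(\Lambda),\qquad\theta_j(K)=\mathbb E_{\Lambda\subset K}\,\Theta_j(\Lambda).$$
If $\operatorname{codim}K\le3D$, then $K\cap\kappa$ has non-zero values for all $\kappa\in\mathcal D_j$. We may therefore define, for $j,k\le l$,
$$\sigma_j(K)=\mathbb E_{\kappa\in\mathcal D_j}\,\theta_j(K\cap\kappa),\qquad B_k(K)=8\Big(\theta_k(K)+\sum_{j<k}\big(\beta_j(K)+\sigma_j(K)\big)\Big),$$
where $\kappa$ is uniformly distributed.

**Lemma 2.5.** *(i) Let $k\le l$ and let $K$ be a field on $Y_l$ with $\operatorname{codim}K\le3D$. For every balanced $A$ of size at most $k$,*
$$Q_K(A)\le\tfrac14\big(1+B_k(K)\big).$$

*(ii) On $Y_l$ we have $\mathrm{tr}\,B_l(G)\le1/D$.*

**Proof.** (i) Adding zeros, we may assume that $A$ has size $k$. Choose $A'\in\mathcal A_k$ within distance $\eta$ of $A$. Fix a line field $\Lambda\subset K$, and put $S=S_k(\Lambda)$. For $t\ge0$ we have $t\le2\eta+(2\eta)^{1-p_k}t^{p_k}$. Applying this to $1_SQ_\Lambda(A')1_S$, and using the second inequality in (1.1), we get
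$$1_SQ_\Lambda(A)1_S\le3\eta+\Theta_k(\Lambda).$$
Also $Q_\Lambda(A)\le1$ and $1-1_S\le\sum_{j<k}\nu_j(\Lambda)$. By (1.2) and the first inequality in (1.1),
$$Q_K(A)\le Q_\Lambda(A)\le6\eta+2\Theta_k(\Lambda)+2\sum_{j<k}\nu_j(\Lambda).$$
Average over $\Lambda$, and note that $6\eta<1/4$.

(ii) Every $\Lambda$-path with all its points in $S_k(\Lambda)$ is $(k-1)$-admissible. Otherwise take the least $j<k$ for which it is not $j$-admissible. It then contains a bad path of order $j$, contrary to the definition of $S_k(\Lambda)$. By Proposition 2.3(ii), Lemma 2.4 applies and gives
$$\mathrm{tr}\,\Theta_k(\Lambda)\le k^2|\mathcal A_k|(2\eta)^{1-p_k}\eta^{p_k}\le\delta2^{-k}.$$
The same bound holds for the traces of $\theta_k(G)$ and $\sigma_k(G)$.

At most $|\mathcal D_j|\big(n(r^{-3}|G|-1)\big)^{\ell_j}$ bad paths of order $j$ start at a given point. Each has distinct colours, so it is a $\Lambda$-path with probability $\big((r-1)/(|G|-1)\big)^{\ell_j}$. Therefore
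$$\beta_j(G)\le|\mathcal D_j|(nr^{-2})^{\ell_j}=|\mathcal D_j|r^{-\ell_j}\le\delta2^{-j}.$$
Summing, we find $\mathrm{tr}\,B_l(G)\le16\delta=1/D$. ∎

**Lemma 2.6.** *Let $k<l$ and let $K$ be a field on $Y_l$ with $\operatorname{codim}K\le3D-3$. Then*
$$\mathbb E_{\kappa\in\mathcal D_k}\,B_k(K\cap\kappa)\le B_l(K).$$

**Proof.** We first make an observation. Let $K_1$ be a field on $Y_l$ with $\operatorname{codim}K_1\le3D$, and let $V\subset W_l$ map injectively to $W_{k-1}$. Choose $\kappa\in\mathcal D_k$ uniformly, and then a uniform line field $\Lambda\subset K_1\cap\kappa$. The lines $\Lambda(w)$, $w\in V$, are independent. The law of $\Lambda(w)$ is invariant under the stabilizer of $K_1(w)$ in $GL(G)$, so it is uniform on the lines of $K_1(w)$. Thus $\Lambda|_V$ has the same law as when $\Lambda$ is chosen directly in $K_1$.

Let $j<k$. Apply the observation with $K_1=K$ and with $V$ the set of colours of a bad path of order $j$. Summing over these paths gives
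$$\mathbb E_\kappa\,\beta_j(K\cap\kappa)=\beta_j(K).$$

Next fix $\kappa'\in\mathcal D_j$ and a $\kappa'$-tile $T$ of $Y_l$, with set of colours $V$. By Proposition 2.3(i), $V$ maps injectively to $W_{k-1}$. For $\Lambda\subset\kappa'$, a $\Lambda$-walk starting in $T$ stays in $T$. Hence $\Theta_j(\Lambda)$ is block diagonal for the $\kappa'$-tiles, and its restriction to $T$ depends only on $\Lambda|_V$. Apply the observation with $K_1=K\cap\kappa'$, sum over $T$, and average over $\kappa'$. We obtain
$$\mathbb E_\kappa\,\sigma_j(K\cap\kappa)=\sigma_j(K).$$

Finally, $\mathbb E_\kappa\,\theta_k(K\cap\kappa)=\sigma_k(K)$ by definition. Therefore
$$\mathbb E_\kappa\,B_k(K\cap\kappa)=8\Big(\sigma_k(K)+\sum_{j<k}\big(\beta_j(K)+\sigma_j(K)\big)\Big)\le B_l(K).\qquad∎$$

Let $(e_{\alpha1})_{\alpha\in I}$ be a column of matrix units. For $1\le i\le D$ and $k\ge1$ define the finite matrices
$$J^{i,k}_\alpha=\bigoplus_K\ e_{\alpha1}\otimes P^K_\alpha\big(1+B_k(K)\big)^{-1/2},$$
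where $K$ runs over the fields on $Y_k$ with $\operatorname{codim}K\le3i$. For a family of matrices $a=(a_\alpha)$ put
$$\|a\|_{i,k}=\Big\|\sum a_\alpha\otimes J^{i,k}_\alpha\Big\|,\qquad\|a\|_C=\Big\|\sum a_\alpha^*a_\alpha\Big\|^{1/2}.$$
Write $A_\alpha=a_\alpha^*a_\alpha$. Then $\|a\|^2_{i,k}$ is the least $t\ge0$ such that
$$Q_K(A)\le t\big(1+B_k(K)\big)\quad\text{for all fields $K$ on $Y_k$ with }\operatorname{codim}K\le3i.\tag{2.3}$$

**Proposition 2.7.** *(i) $\|a\|_{i,k}\le\|a\|_C$ for all $a,i,k$.*

*(ii) If $i<D$ and $k<l$, then $\|a\|_{i,l}\le\|a\|_{i+1,k}$ for all $a$.*

*(iii) For each $l$ there is a family $b^l$ with $\|b^l\|_C=1$ such that, for all $i$,*
$$\|b^l\|_{i,l}\ge(1+1/D)^{-1/2}\qquad\text{and}\qquad\|b^l\|_{i,k}\le1/2\quad\text{for }k\ge|Y_l|.$$

**Proof.** Part (i) follows from (1.2) and (2.3).

(ii) Put $t=\|a\|^2_{i+1,k}$, and let $K$ be a field on $Y_l$ with $\operatorname{codim}K\le3i$. Fix $\kappa\in\mathcal D_k$ and a $\kappa$-tile $T$ of $Y_l$. By Proposition 2.3(i), the covering identifies the points and colours of $T$ with those of a $\kappa$-tile $\overline T$ of $Y_k$. Transport $K\cap\kappa$ to the colours of $\overline T$, and give the value $G$ to all other colours in $W_k$. This defines a field $\overline K$ on $Y_k$ with $\operatorname{codim}\overline K\le3(i+1)$.

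No $(K\cap\kappa)$-step leaves $T$, and no $\overline K$-step leaves $\overline T$. The identification matches these steps. It also matches the fields in $\mathcal D_j$ and the bad paths of order $j$, for $j<k$. Being bijective on colours, it matches the laws of the random line fields. Consequently
$$Q_{K\cap\kappa}(A)|_T=Q_{\overline K}(A)|_{\overline T},\qquad B_k(K\cap\kappa)|_T=B_k(\overline K)|_{\overline T},$$
and these are restrictions to reducing subspaces. Apply (2.3) to $\overline K$ and sum over $T$. Together with (1.2), this gives on $Y_l$
$$Q_K(A)\le Q_{K\cap\kappa}(A)\le t\big(1+B_k(K\cap\kappa)\big).$$
Average over $\kappa$. By Lemma 2.6 we get $Q_K(A)\le t(1+B_l(K))$, as required.

(iii) Take $b^l_\alpha=n^{-1/2}\overline{P^G_\alpha}$ on $\ell_2(Y_l)$. The associated positive family is the mirror family $A^{Y_l}$, and $\|b^l\|_C=1$. Evaluate (2.3) for the field $G$ at the vector $\Omega$. By (1.4) and Lemma 2.5(ii),
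$$1\le\|b^l\|^2_{i,l}\,\big(1+\mathrm{tr}\,B_l(G)\big)\le\|b^l\|^2_{i,l}\,(1+1/D).$$
The upper bound is Lemma 2.5(i), since the mirror family is balanced and has size $|Y_l|$. ∎

We now prove the two theorems.

**Proof of Theorem 0.3.** Define linear maps $T_{i,k}$ on $\mathbb C^I$ by
$$T_{i,k}(e_\alpha)=J^{i,k}_\alpha\oplus\lambda^{-1}e_{\alpha1},$$
so that $\|T_{i,k}(a)\|=\max\{\|a\|_{i,k},\lambda^{-1}\|a\|_C\}$. For $k<l$, Proposition 2.7 gives
$$\|T_{i,l}(a)\|\le\|T_{i+1,k}(a)\|\quad(i<D),\qquad\|T_{D,l}(a)\|\le\|a\|_C\le\lambda\|T_{1,k}(a)\|.\tag{2.4}$$
Read the index $i$ modulo $D$. On $F=(\mathbb C^I)^{\otimes D}$ put
$$H_k=\bigoplus_{j\in\mathbb Z/D\mathbb Z}T_{j+1,k}\otimes T_{j+2,k}\otimes\cdots\otimes T_{j+D,k}.$$
The norm $\|H_k(f)\|$ lies between $\lambda^{-D}$ times the Euclidean norm of $f$ and that norm.

By (2.4), the $j$-th summand of $H_l$ is the composition of the $(j+1)$-st summand of $H_k$ with a tensor product of $D$ maps. One of these has c.b. norm at most $\lambda$, and the others are complete contractions. This proves (0.1).

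Let $a_l=(b^l)^{\otimes D}$, where $b^l$ is viewed as a matrix over $\mathbb C^I$. Then
$$\|H_k(a_l)\|=\prod_{i=1}^D\|T_{i,k}(b^l)\|.$$
For $k=l$ this is at least $(1+1/D)^{-D/2}\ge e^{-1/2}>1/2$. For $k\ge|Y_l|$ it equals $\lambda^{-D}$, because $\lambda\le2$. This proves (0.2). ∎

**Proof of Theorem 0.2.** We may assume $\lambda\le2$. For each $D\ge2$ take $F_D$ and $H_{D,k}\colon F_D\to B(\mathcal H_{D,k})$ from Theorem 0.3, with $\dim\mathcal H_{D,k}<\infty$. Put
$$\mathcal H_D=\bigoplus_k\mathcal H_{D,k},\qquad\mathcal H=\bigoplus_D\mathcal H_D .$$
For $f\in F_D$, let $h_{D,k}(f)\in B(\mathcal H)$ act as $H_{D,l}(f)$ on $\mathcal H_{D,l}$ for $l\ge k$, and as $0$ on all other summands. Let $X$ be the closed span of $K(\mathcal H)$ and the spaces $h_{D,1}(F_D)$. It is separable.

We first check exactness. Let $\Pi_k$ be the finite rank projection onto the sum of the $\mathcal H_{D,l}$ with $D,l\le k$. The spaces
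$$X_k=\Pi_kB(\mathcal H)\Pi_k+\sum_{D\le k}h_{D,k+1}(F_D)$$
increase and have dense union in $X$. The summands of $X_k$ act on mutually orthogonal subspaces. By (0.1), every matrix $x$ over $X_k$ satisfies
$$\|x\|\le\lambda\,\|\Pi_{k+1}x\Pi_{k+1}\|.$$
Hence $ex(X_k)\le\lambda$ for all $k$, and so $ex(X)\le\lambda$.

Let $q$ be the quotient map onto the Calkin algebra, and let $E_D=qh_{D,1}(F_D)$. We identify $E_D$ with $F_D$ equipped with the matrix norms $\limsup_k\|H_{D,k}(a)\|$. By (0.2), each $H_{D,l}$ has c.b. norm at least $\lambda^D/2$ on $E_D$. We claim that
$$v\colon E_D\to B(\mathcal H)\text{ linear},\quad qv=id\qquad\Longrightarrow\qquad\|v\|_{cb}\ge\lambda^D/2.\tag{2.5}$$
Indeed, $v-h_{D,1}$ takes compact values. Its compressions to $\mathcal H_{D,l}$ therefore tend to $0$ pointwise, hence in c.b. norm, as $l\to\infty$. Thus $\|v\|_{cb}\ge\limsup_l\|H_{D,l}\|_{cb}$, which proves the claim.

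Now suppose that $X$ is $C$-locally reflexive, and fix $D$. Let $u\colon E_D\to X^{**}$ be the point weak-$*$ limit of the maps $h_{D,k}$ along a free ultrafilter. For a matrix $a$ over $E_D$,
$$\|u(a)\|\le\lim_k\,\sup_{l\ge k}\|H_{D,l}(a)\|=\|a\|.$$
So there is a net $v_\iota\colon E_D\to X$ with $\|v_\iota\|_{cb}\le C$ which tends to $u$ in the point weak-$*$ topology.

Let $\rho$ denote compression to $\mathcal H_D$. Then $q\rho$ maps $X$ into the finite dimensional space $E_D$, and $q\rho h_{D,k}=id$ for all $k$. Consequently $w_\iota=q\rho v_\iota$ tends to the identity of $E_D$ in c.b. norm. Eventually $w_\iota$ is invertible, and $\|w_\iota^{-1}\|_{cb}\to1$. Applying (2.5) to $\rho v_\iota w_\iota^{-1}$, we obtain $C\ge\lambda^D/2$. Since $D$ is arbitrary, this is a contradiction. ∎

## §3. Some applications

Oikhberg and Rosenthal [OR] proved that $K(\ell_2)$ is completely complemented in every separable locally reflexive operator space containing it. By [EOR], this applies to separable spaces with exactness constant $1$. It does not extend to any larger constant.

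**Corollary 3.1.** *For every $\lambda>1$ there is a separable operator space $X\supset K(\ell_2)$ with $ex(X)\le\lambda$ which admits no completely bounded projection onto $K(\ell_2)$.*

**Proof.** Take $X$ as above. If $P$ were such a projection, then $q(x)\mapsto x-Px$ would be a lifting of $q(X)$ with c.b. norm at most $1+\|P\|_{cb}$. Its restrictions to the spaces $E_D$ would contradict (2.5). ∎

No uniform estimate is available even for finite dimensional extensions of the compact operators.

**Corollary 3.2.** *For every $\lambda>1$ and $C\ge1$ there is an operator space $X_0$ with $K(\ell_2)\subset X_0\subset B(\ell_2)$ and $\dim X_0/K(\ell_2)<\infty$, such that $ex(X_0)\le\lambda$ and $X_0$ is not $C$-locally reflexive.*

**Proof.** Assume $\lambda\le2$ and choose $D$ with $\lambda^D>2C$. The space $X_0=K(\mathcal H_D)+h_{D,1}(F_D)$ is a subspace of $X$, so $ex(X_0)\le\lambda$. All the maps $h_{D,k}$ take their values in $X_0$. Hence the last part of the proof of Theorem 0.2 applies to $X_0$ without change. ∎

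**Remark.** We do not know whether the space in Theorem 0.2 can be chosen so that its identity factors approximately through matrix algebras, with uniformly bounded c.b. norms. Our construction embeds each $X_k$ in a matrix algebra, but it gives no uniformly bounded extensions of the inverse maps with values in $X$.
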